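\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Fourier cubature beyond sphere packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice cubature formula that is exact for the frequencies in a convex body
$K\subset\R^n$ amounts to a lattice packing of $K$. Kuperberg asked whether a
non-lattice formula can be better than the best lattice. We show that when $K$
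is the Euclidean ball it can be exponentially better. For large $n$ we
construct formulas with fewer than $0.602^n$ points per frequency, whereas
every lattice formula, and indeed every positive formula, needs more than
$0.757^n$. Explicit formulas with 12 and 98 points per period beat the $E_8$
and Leech lattices. Every unconditional body has formulas with about
$(\ln 4)^{-n}$ points per frequency.

These formulas have negative weights. We also answer the question with equal
weights, for a convex body in $\R^9$. The same body has a packing by
translates that is denser than all of its lattice packings.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a convex body which is symmetric about the origin. Let
$\Gamma\subset\R^n$ be a lattice, let $\Lambda$ be its dual lattice, and let
$\det\Lambda$ be the covolume of $\Lambda$. A \emph{formula} $F$ with period
$\Gamma$ consists of points $p_1,\ldots,p_N\in\R^n/\Gamma$ and real weights
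$w_a$ with sum 1. Its Fourier transform is
$$\hF(k)=\sum_{a=1}^N w_a e^{2\pi i\,k\cdot p_a},\qquad k\in\Lambda.$$
We call $F$ a \emph{Fourier $K$-cubature formula}, or a \emph{$K$-formula}, if
$\hF(k)=0$ for every nonzero $k\in\Lambda$ in the interior of $K$. This says
that $F$ correctly averages each $\Gamma$-periodic function with frequencies
in that interior. The formula is \emph{positive} if every $w_a>0$, and it is a
\emph{lattice formula} if $N=1$. Its \emph{density} is $N\det\Lambda$, the
number of points per unit volume. We define
$$\rho(K)=\inf_F\frac{N\det\Lambda}{\Vol K},$$
where $F$ runs over all $K$-formulas of all periods. We define $\rho_+(K)$ and
$\rho_L(K)$ in the same way using positive formulas and lattice formulas. Then
$$\rho(K)\le\rho_+(K)\le\rho_L(K),$$
and all three numbers are invariant under linear maps. They count the points
needed per frequency by trigonometric cubature of high degree
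(Proposition~\ref{p:degree}). The cross polytope corresponds to ordinary
trigonometric degree, and the unit ball $B_n$ to Euclidean degree
\cite{Trefethen}.

A lattice formula is a $K$-formula exactly when the translates
$\Lambda+\frac12K$ form a packing. So if $\delta_L(K)$ is the lattice packing
density of $K$, then
$$\rho_L(K)=\frac1{2^n\delta_L(K)}$$
\cite{Frolov,Kuperberg}. The Minkowski--Hlawka theorem gives $\rho_L(K)\le1$.
Klartag \cite{Klartag} improved this to $\rho_L(B_n)=O(n^{-2})$, but an
exponential improvement for the ball is a famous open problem. Counting the
parameters in a general formula suggests only $1/(n+1)$ points per frequency.
Kuperberg \cite[\S7]{Kuperberg} posed the problem of finding $\rho(K)$ and
$\rho_+(K)$, and asked for examples in which a non-lattice formula is better
than the best lattice formula.

Here is such an example. The $E_8$ lattice consists of the vectors $k\in\R^9$
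with coordinate sum 0 whose coordinates lie in $\frac13\Z$ and are all
congruent modulo 1. Its nonzero vectors have $|k|^2=2,4,6,\ldots$. The 240
roots, with $|k|^2=2$, are the permutations of
$$(1,-1,0,\ldots,0)\qquad\text{and}\qquad
\pm\tfrac13(2,2,2,-1,-1,-1,-1,-1,-1).$$
The function
\begin{equation}\label{e:e8}
\hF(k)=\frac14\sum_{i=1}^9(-1)^{3k_i}+\frac1{12}-\frac43\cos 2\pi k_1
\end{equation}
on $\Lambda=E_8$ is the Fourier transform of a formula with $9+1+2=12$ points.
It takes the value 1 at the origin. Its value on the first type of root is
$\frac54+\frac1{12}-\frac43=0$, and on the second type it is
$-\frac34+\frac1{12}+\frac23=0$. Thus $F$ is a $2B_8$-formula with density 12.
The best lattice formula for $2B_8$ has $\Lambda=\sqrt2E_8$ and density 16. So
two negative weights are enough to beat the densest sphere packing in $\R^8$.

Section~\ref{s:shell} develops this idea, which is to cancel whole shells of a
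lattice with a few points. It gives further examples in dimensions 7 and 24,
and our main construction. Together with the lower bounds of
Section~\ref{s:lower}, that construction shows that for large $n$,
$$2^{-n}\le\rho(B_n)<0.602^n,\qquad 0.757^n<\rho_+(B_n)\le\rho_L(B_n).$$
Hence Fourier cubature for the ball is not governed by sphere packing or by
counting parameters, even on the exponential scale.

Section~\ref{s:dyadic} proves that $\rho(K)\le(\ln4)^{-n}$ for every
unconditional body $K$, including the cross polytope. Section~\ref{s:equal}
turns to positive weights. It gives a body $K\subset\R^9$ with
$\rho_+(K)<\rho_L(K)$, and shows that the translative packing density of this
body is greater than its lattice packing density.

\section{Shell constructions}
\label{s:shell}

Suppose that $\Lambda$ is a densest lattice for $B_n$, that its least nonzero
value of $|k|^2$ is $m$, and that the next value is $m'$. If a formula with $N$
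points has $\hF=0$ on the shell $|k|^2=m$, then it is a
$\sqrt{m'}B_n$-formula, and
\begin{equation}\label{e:ratio}
\rho(B_n)\le N\Big(\frac m{m'}\Big)^{n/2}\rho_L(B_n).
\end{equation}

\begin{theorem}\label{th:small}
The ratio $\rho(B_n)/\rho_L(B_n)$ is at most
$$\frac{10}{2^{7/2}}<0.89,\qquad\frac34,\qquad
98\Big(\frac23\Big)^{12}<0.76$$
in dimensions $7$, $8$, and $24$, respectively.
\end{theorem}

\begin{proof}
The densest lattices in these dimensions are $E_7$, $E_8$, and the Leech
lattice \cite{Blichfeldt,CKMRV}. We use their standard coordinates
\cite[Ch.~4]{CS:splag}. The case $n=8$ is equation \eqref{e:e8}.

The lattice $E_7$ consists of the vectors in $\Z^8\cup(\Z+\frac12)^8$ with
coordinate sum 0. It has $m=2$ and $m'=4$, and its roots are the permutations
of $(1,-1,0^6)$ and $\frac12(1^4,(-1)^4)$. The sum $\sum_i e^{\pi ik_i}$ is 8
at the origin, 4 on the first type of root, and 0 on the second. Therefore
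$$\hF(k)=\frac14\sum_{i=1}^8e^{\pi ik_i}-\frac12-\frac12e^{2\pi ik_1}$$
defines a formula with 10 points that cancels the roots.

The Leech lattice has $m=4$ and $m'=6$. In the coordinates $x=\sqrt8\,k$, its
minimal vectors have the shapes
$$(2^8,0^{16}),\qquad(4^2,0^{22}),\qquad(3,1^{23})$$
up to order and signs. Let
$$\phi(y)=4\cos\frac{\pi y}4-\cos\frac{\pi y}2.$$
Its values at $0,1,2,3,4$ are $3,\ 2\sqrt2,\ 1,\ -2\sqrt2,\ -5$. So
$\sum_i\phi(x_i)$ is 72 at the origin, and it is $56$, $56$, and $44\sqrt2$ on
the three shapes. Therefore
$$\hF(k)=\frac1{16}\Big(\sum_{i=1}^{24}\phi(x_i)-(28+22\sqrt2)
    -(28-22\sqrt2)(-1)^{x_1}\Big)$$
defines a formula with $4\cdot24+2=98$ points that cancels the minimal
vectors. In each case we finish with \eqref{e:ratio}.
\end{proof}

In high dimensions it pays to cancel about $n/3$ shells at once.

\begin{theorem}\label{th:main}
The Euclidean ball satisfies
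$$\limsup_{n\to\infty}\rho(B_n)^{1/n}\le\frac{4^{4/3}}{\sqrt{12\pi e+9}}
    =0.6013\ldots.$$
\end{theorem}

\begin{remark}
It is well known that negative weights can save points when the degree is
small compared with the dimension; see Grundmann and M\"oller \cite{GM} for the
simplex and Dillon \cite{Dillon} for the sphere. Theorem~\ref{th:main} concerns
the other extreme, in which the degree goes to infinity first.

The proof combines several known devices. We annihilate a short list of norms
with a polynomial, as in the method of Delsarte, Goethals, and Seidel
\cite{DGS}. A polynomial of degree $s$ in $|k|^2$ has degree $2s$ in $k$, but
it costs only about as many points as there are monomials of degree $s$. This
halving is the phenomenon behind the Grundmann--M\"oller formula, and behind
the border rank of powers of a quadric as found by Flavi, Jelisiejew, and
Micha{\l}ek \cite{FJM}. We make it exact by a one-variable interpolation, in
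the spirit of Bini \cite{Bini}. Finally, Lemma~\ref{l:lattice} is a version of
the Conway--Thompson theorem \cite[Ch.~II]{MH} with control of the
denominators.
\end{remark}

\begin{lemma}\label{l:radial}
Let $P$ be a real polynomial of degree at most $s$, and let $M$ be a positive
integer. Then there are
$$N\le(2s+1)(2sM+1)\binom{n+s}{n}$$
points $p_a\in\R^n$ and real weights $w_a$ such that
$$\sum_{a=1}^Nw_ae^{2\pi i\,k\cdot p_a}=P(|k|^2)$$
for every $k\in\Z^n$ with $|k|^2\le M$.
\end{lemma}

\begin{proof}
For $y\in\R^n$, let
$$\lambda(y)=\sum_{i=1}^n(e^{y_i}-1)-\sinh(y_1+\cdots+y_n).$$
The linear terms cancel, so
$$\lambda(y)=\tfrac12|y|^2+O(|y|^3).$$
Also $\lambda$ is a real linear combination of the exponentials $e^{v\cdot y}$
with $v\in\{0,e_1,\ldots,e_n,\pm\one\}$, where $\one=(1,\ldots,1)$. Let
$$S=\Big\{\alpha+r\one\ \Big|\ \alpha\in\Z_{\ge0}^n,\ r\in\Z,\
    \sum_i\alpha_i+|r|\le s\Big\},$$
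so that $|S|\le(2s+1)\binom{n+s}n$. For $0\le j\le s$ we can expand
$$\lambda(y)^j=\sum_{v\in S}c_{j,v}e^{v\cdot y}$$
with real coefficients. The homogeneous parts of degree $2j$ of the two sides
give the polynomial identity
$$\Big(\frac{|y|^2}2\Big)^j=\frac1{(2j)!}\sum_{v\in S}c_{j,v}(v\cdot y)^{2j}.$$
Taking a linear combination over $j$, we obtain real, even polynomials $\phi_v$
in one variable such that
$$P(|y|^2)=\sum_{v\in S}\phi_v(v\cdot y).$$

Now let $k\in\Z^n$ with $|k|^2\le M$. Each $v\in S$ has integer coordinates of
size at most $s$. So $v\cdot k$ is an integer, and
$$|v\cdot k|\le s\sum_i|k_i|\le s|k|^2\le sM.$$
Let $q=2sM+1$. The restriction of $\phi_v$ to the integers in $[-sM,sM]$ is a
real, even function on $\Z/q$. Its Fourier coefficients $b_{v,h}$ are therefore
real, and
$$P(|k|^2)=\sum_{v\in S}\sum_{h=0}^{q-1}b_{v,h}\,e^{2\pi i\,k\cdot hv/q}.$$
We take the points $hv/q$ with the weights $b_{v,h}$.
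\end{proof}

\begin{lemma}\label{l:lattice}
Fix $0<\tau<1/(2\pi e)$. If $n$ is large and $p$ is a prime with $n<p\le2n$,
then there is a sublattice $\Lambda\subset\Z^n$ with
$\det\Lambda\le2p^{n/2+1}$ such that, for every nonzero $k\in\Lambda$, the
integer $|k|^2$ is divisible by $2p$ and is greater than $\tau pn$.
\end{lemma}

\begin{proof}
The quadratic form $\sum x_i^2$ on $\F_p^n$ has totally isotropic subspaces of
dimension $d=\lfloor(n-1)/2\rfloor$. Choose such a subspace $C$ uniformly at
random, and let
$$\Lambda=\Big\{k\in\Z^n\ \Big|\ k\bmod p\in C,\ \sum_ik_i\text{ is even}\Big\}.$$
Then $\det\Lambda=2p^{n-d}\le2p^{n/2+1}$, and $2p$ divides $|k|^2$ for all
$k\in\Lambda$.

Every element of $\F_p$ is a sum of two squares, so $\F_p^n$ has at least
$p^{n-2}-1$ nonzero isotropic vectors. By Witt's theorem the orthogonal group
permutes them transitively. Hence any given nonzero vector of $\F_p^n$ lies in
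$C$ with probability at most
$$\frac{p^d-1}{p^{n-2}-1}\le p^{2-n/2}.$$
Let $r^2=\tau pn$. Since $r<p$, a nonzero integer vector with $|k|\le r$ is
nonzero modulo $p$. Unit cubes centered at these vectors lie in the ball of
radius $r+\sqrt n/2$, and $\Vol B_n\le(2\pi e/n)^{n/2}$. So the expected number
of such vectors in $\Lambda$ is at most
$$p^{2-n/2}\Big(\frac{2\pi e}n\Big)^{n/2}\Big(r+\frac{\sqrt n}2\Big)^n
=p^2(2\pi e\tau)^{n/2}\Big(1+\frac1{2\sqrt{\tau p}}\Big)^n.$$
The last factor is $e^{O(\sqrt n)}$ and $2\pi e\tau<1$, so the expectation
tends to 0. Thus some choice of $C$ leaves no such vector in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $\tau$, $p$, and $\Lambda$ as in Lemma~\ref{l:lattice}, and let
$$j_0=\lfloor\tau n/2\rfloor,\qquad s=\lceil n/3\rceil,\qquad
R^2=2p(j_0+s+1).$$
If $k\in\Lambda$ and $0<|k|<R$, then $|k|^2=2pj$ with $j_0<j\le j_0+s$. Apply
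Lemma~\ref{l:radial} with $M=R^2=O(n^2)$ and
$$P(u)=\prod_{j=j_0+1}^{j_0+s}\Big(1-\frac u{2pj}\Big),$$
and reduce the points modulo the dual lattice of $\Lambda$. The weights have
sum $P(0)=1$, and $\hF(k)=0$ for $k\in\Lambda$ with $0<|k|<R$. So we have an
$RB_n$-formula. By Stirling's formula, its number of points is
$$N\le n^{O(1)}\binom{n+s}n=\Big(\frac{4^{4/3}}3\Big)^{n+o(n)}.$$
Since $R^2\ge pn(\tau+\frac23)$, Stirling's formula also gives
$$\Vol(RB_n)\ge n^{-O(1)}\Big(2\pi e\,p\,\big(\tau+\tfrac23\big)\Big)^{n/2}.$$
The factor $p^{n/2}$ cancels against $\det\Lambda$, and we are left with
$$\limsup_{n\to\infty}\Big(\frac{N\det\Lambda}{\Vol(RB_n)}\Big)^{1/n}
\le\frac{4^{4/3}}{3\sqrt{2\pi e\tau+4\pi e/3}}.$$
Letting $\tau\to1/(2\pi e)$ proves the theorem.
\end{proof}

\section{Dyadic constructions}
\label{s:dyadic}

The shell construction needs the norm of $K$ to be quadratic. A weaker
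exponential saving is available for many more bodies. Recall that $K$ is
\emph{unconditional} if it is invariant under changing the sign of any one
coordinate.

\begin{theorem}\label{th:dyadic}
If $K\subset\R^n$ is an unconditional convex body, then
$$\rho(K)\le(\ln4)^{-n}=(0.7213\ldots)^n.$$
\end{theorem}

\begin{remark}
The formulas in the proof are Smolyak's \cite{Smolyak}. They were applied to
trigonometric degree by Cools, Novak, and Ritter \cite{CNR}. What we add is an
average over the scale of each coordinate, which plays the role of the average
over lattices in the Minkowski--Hlawka theorem.
\end{remark}

\begin{proof}
Choose $a_1,\ldots,a_n>0$ and let $\Lambda=a_1\Z\times\cdots\times a_n\Z$. On
the circle $\R/a_i^{-1}\Z$, let $Q_{i,l}$ be the equal-weight formula on the
subgroup of order $2^l$. Let
$$D_{i,0}=Q_{i,0},\qquad D_{i,l}=Q_{i,l}-Q_{i,l-1}\quad(l\ge1).$$
Define $b_i(0)=0$ and $b_i(l)=2^{l-1}a_i$ for $l\ge1$. The Fourier transform of
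$D_{i,0}$ is identically 1. For $l\ge1$, the transform of $D_{i,l}$ is $-1$ at
the odd multiples of $b_i(l)$ and is 0 elsewhere on $a_i\Z$. Hence
$\sum_l\widehat D_{i,l}(k_i)$ is 1 if $k_i=0$ and is 0 otherwise, and every
nonzero term of this sum has $b_i(l)\le|k_i|$.

Let $I$ be the set of $l\in\Z_{\ge0}^n$ such that
$(b_1(l_1),\ldots,b_n(l_n))\in K$, and let
$$F=\sum_{l\in I}D_{1,l_1}\otimes\cdots\otimes D_{n,l_n}.$$
Since $K$ is convex and unconditional, a point stays in $K$ when the absolute
values of its coordinates are decreased. So if $k\in\Lambda\cap K$, then every
$l\in\Z_{\ge0}^n$ with $\prod_i\widehat D_{i,l_i}(k_i)\ne0$ lies in $I$. It
follows that
$$\hF(k)=\prod_{i=1}^n\sum_{l\ge0}\widehat D_{i,l}(k_i),$$
which is 1 at $k=0$ and 0 otherwise. Thus $F$ is a $K$-formula.

For the same reason $I$ is closed downward. We can therefore count each point
of $F$ at the vector $l\in I$ for which its $i$th coordinate has order exactly
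$2^{l_i}$. A circle has one point of order 1 and $2^{l-1}$ points of order
$2^l$. So the density of $F$ is at most
\begin{equation}\label{e:count}
\sum_{l\in I}\prod_{i=1}^nc_i(l_i),\qquad\text{where }
c_i(0)=a_i\text{ and }c_i(l)=b_i(l)\text{ for }l\ge1.
\end{equation}

Now let $a_i=2^{\theta_i-J}$, where the $\theta_i$ are independent and uniform
in $[0,1)$. The terms of \eqref{e:count} with some $l_i=0$ contribute
$O(2^{-J})$ in total as $J\to\infty$, because $K$ is bounded. As $l\ge1$ and
$\theta_i$ vary, $b=b_i(l)$ runs once over $[2^{-J},\infty)$, and
$b\,d\theta_i=db/\ln2$. So the expected sum of the other terms is at most
$$\frac{\Vol(K\cap\R_{\ge0}^n)}{(\ln2)^n}=\frac{\Vol K}{(2\ln2)^n}.$$
Some choice of the $\theta_i$ does at least as well as the average, and we let
$J\to\infty$.
\end{proof}

The next proposition converts any bound on $\rho(K)$ into formulas on the
standard torus. For lattice formulas it is well known \cite{Frolov,Kuperberg}.

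\begin{proposition}\label{p:degree}
Let $N(K,t)$ be the fewest points in a formula on $\R^n/\Z^n$ that is exact for
all frequencies in the interior of $tK$. Then
$$\lim_{t\to\infty}\frac{N(K,t)}{t^n\Vol K}=\rho(K).$$
The same holds for positive formulas and $\rho_+(K)$.
\end{proposition}

\begin{proof}
The ratio is at least $\rho(tK)=\rho(K)$ by definition. Conversely, let $F$ be
a $K$-formula, let $U$ be a basis matrix of its lattice $\Lambda$, and fix
$\eps>0$. Let $U_t$ be an integer matrix nearest to $(1+\eps)tU$, and let
$A_t=U_tU^{-1}$. Then $A_t/t$ tends to $1+\eps$ times the identity, so
$A_tK\supseteq tK$ for large $t$.

Apply the inverse transpose of $A_t$ to the points and the period of $F$. The
result is an $A_tK$-formula whose density is $|\det A_t|$ times that of $F$.
Its frequency lattice $A_t\Lambda$ lies in $\Z^n$, so its period contains
$\Z^n$. Lift it to $\R^n/\Z^n$, dividing each weight equally among the
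preimages of its point. The Fourier transform is unchanged on $A_t\Lambda$ and
is zero on the rest of $\Z^n$. The number of points is now the density, which
is $((1+\eps)^n+o(1))t^n$ times the density of $F$.
\end{proof}

\begin{corollary}
For fixed $n$ and $t\to\infty$, the torus $\R^n/\Z^n$ has formulas of
trigonometric degree $t$ with at most
$$(1+o(1))\frac{(2t)^n}{n!\,(\ln4)^n}$$
points. If $n$ is large and then $t$ is large, it has formulas that are exact
for all frequencies $|k|\le t$ and have fewer than $0.602^n\Vol(tB_n)$ points.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{p:degree} at $t+1$, using Theorem~\ref{th:dyadic} for
the cross polytope and Theorem~\ref{th:main} for the ball.
\end{proof}

\section{An equal-weight construction}
\label{s:equal}

Negative weights are essential to the results so far. To beat every lattice
with positive weights, we look for a non-lattice formula that ties with the
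best lattice for the ball, but whose spectrum touches the ball in fewer places.
Then we enlarge the ball everywhere else.

Let $D_9$ be the lattice of integer vectors in $\R^9$ with even coordinate sum.
Its \emph{roots} are the vectors $\pm e_i\pm e_j$ with $i\ne j$. Let
$h=(\frac12,\ldots,\frac12)$, and let
$$X=D_9\cup(D_9+h).$$
The set $X$ has density 1. It is not a lattice, because $2h\notin X$. Finally
let
$$K=\Big\{x\in\R^9\ \Big|\ |x|\le\tfrac32,\
    |x_i|+|x_j|\le2\text{ for all }i\ne j\Big\}.$$

\begin{theorem}\label{th:nine}
The set $X$ with equal weights is a $K$-formula of density 1, while the lattice
$K$-formulas have minimum density greater than 1. In particular,
$$\rho_+(K)<\rho_L(K).$$
Moreover, the translates $X+\frac12K$ form a packing that is denser than every
lattice packing of $\frac12K$.
\end{theorem}

\begin{remark}
The set $X$ is the diamond packing $D_9^+$. Conway and Sloane \cite{CS:best}
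observed that it is as dense as the laminated lattice $\Lambda_9$, although its
two cosets do not touch. Its Fourier self-duality is discussed by Cohn, Kumar,
and Sch\"urmann \cite{CKS}. The hard part of the proof is the computer-assisted
theorem of Dutour Sikiri\'c and van Woerden \cite{DW} that Hermite's constant
in dimension 9 is 2: every lattice $L\subset\R^9$ has a nonzero vector with
\begin{equation}\label{e:hermite}
|x|^2\le2(\det L)^{2/9}.
\end{equation}

The translative and lattice packing densities of a convex body agree in the
plane \cite{Rogers}, and it is an old question whether they agree in every
dimension; see \cite{BMP} for background. We do not know of an earlier
counterexample, but the last assertion of the theorem is a short step from
\cite{DW} and others may have noticed it.
\end{remark}

\begin{proof}
Let $Y=D_9\cup(\Z^9+h)$. A nonzero vector in $Y$ either is a root or has length
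at least $\frac32$. In neither case is it in the interior of $K$.

As a formula, $X$ has period $D_9$ and two points of weight $\frac12$. The dual
lattice is $\Z^9\cup(\Z^9+h)$, and
$$\hF(k)=\tfrac12\big(1+e^{\pi i(k_1+\cdots+k_9)}\big).$$
This vanishes on the integer vectors with odd sum. So $\hF$ is supported in
$Y$, and $X$ is a $K$-formula. Since $X-X\subseteq Y$ as well, the translates
$X+\frac12K$ form a packing.

Call a lattice \emph{admissible} if it has no nonzero point in the interior of
$K$. By Mahler's compactness theorem, some admissible lattice $L$ has the least
covolume \cite[Ch.~V]{Cassels}. Both remaining claims say that $\det L>1$.
Suppose instead that $\det L\le1$.

By the Cauchy--Schwarz inequality, $K$ contains $\sqrt2B_9$, and the only
points of $\sqrt2B_9$ on the boundary of $K$ are the roots. Hence every nonzero
vector of $L$ has $|x|^2\ge2$, and those with $|x|^2=2$ are roots. By
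\eqref{e:hermite}, $\det L=1$ and $L$ is a densest lattice for the ball. By the
theorem of Korkine and Zolotareff, a densest lattice is perfect
\cite[Ch.~3]{Martinet}. That is, the matrices $xx^T$, as $x$ runs over the
minimal vectors of $L$, span the 45-dimensional space of symmetric matrices.

The $(i,j)$ entry of $xx^T$, for $i\ne j$, is nonzero only if the root $x$ is
supported on $\{i,j\}$. So for each of the 36 pairs $\{i,j\}$, the lattice $L$
contains at least one of $e_i+e_j$ and $e_i-e_j$. Since $45>36$, it contains
both of them for some pair, and then $2e_i\in L$. It follows that $L$ contains
both $e_l+e_i$ and $e_l-e_i$ for every $l\ne i$. These vectors generate $D_9$.
Thus $L$ contains $D_9$, with index 2.

Let $v\in L\setminus D_9$, so that $2v\in D_9$. If $v$ is an integer vector,
then $L=\Z^9$, which is not admissible. Otherwise let $m>0$ be the number of
odd coordinates of $2v$. It is even, so $m\le8$. The coset $v+D_9$ contains a
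vector with entries $\pm\frac12$ in those $m$ positions and 0 elsewhere,
because changing one sign corrects the parity of the coordinate sum. This
vector has $|x|^2=m/4\le2$ and is not a root, a contradiction.
\end{proof}

\section{Lower bounds}
\label{s:lower}

The two bounds in this section are standard in other settings. We prove them in
the form that we need. The first is the bound of Stroud \cite{Stroud} and
Mysovskikh \cite{Mysovskikh}, and it allows weights of either sign.

\begin{proposition}\label{p:stroud}
Every symmetric convex body $K\subset\R^n$ satisfies $\rho(K)\ge2^{-n}$.
\end{proposition}

\begin{proof}
Let $F$ be a $K$-formula. By averaging, some translate of the interior of
$\frac12K$ contains a set $S\subset\Lambda$ with
$|S|\ge2^{-n}\Vol K/\det\Lambda$. The differences of elements of $S$ lie in the
interior of $K$, so the matrix $\hF(k-k')$ with $k,k'\in S$ is the identity. It
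is also a sum of $N$ matrices of rank one. Hence $N\ge|S|$.
\end{proof}

The second is the linear programming bound for designs \cite{DGS,Yudin},
written with the test functions of Cohn and Elkies \cite{CE}. Here
$\hf(x)=\int f(k)e^{-2\pi i\,k\cdot x}dk$.

\begin{proposition}\label{p:lp}
Let $f:\R^n\to\R$ be continuous, integrable, and positive definite. Suppose
that $f(0)>0$ and that $f\le0$ outside the interior of $K$. Then every positive
$K$-formula has density at least $\hf(0)/f(0)$.
\end{proposition}

\begin{proof}
The function $\hf$ is continuous, non-negative, and integrable. Let $F$ be a
positive $K$-formula with period $\Gamma$. Averaging $f(k-k')$ over $k$ and
$k'$ in larger and larger boxes in $\Lambda$ shows that the sum of the negative
values of $f$ on $\Lambda$ is at most the sum of its positive values in
absolute value. There are finitely many positive values, so
$$H(x)=\det\Lambda\sum_{k\in\Lambda}f(k)e^{2\pi i\,k\cdot x}$$
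converges absolutely and is continuous. It has the same Fourier coefficients as
$\sum_{\gamma\in\Gamma}\hf(x+\gamma)$. Hence $H\ge\hf\ge0$ almost everywhere,
and by continuity everywhere. Since the weights are positive and have sum 1,
$$\frac{\hf(0)}N\le H(0)\sum_aw_a^2\le\sum_{a,b}w_aw_bH(p_a-p_b)
=\det\Lambda\sum_{k\in\Lambda}f(k)|\hF(k)|^2.$$
Each term on the right with $k\ne0$ is at most 0, so the right side is at most
$f(0)\det\Lambda$.
\end{proof}

\begin{corollary}\label{c:gap}
For all large $n$,
$$\rho(B_n)<0.602^n\qquad\text{and}\qquad0.757^n<\rho_+(B_n)\le\rho_L(B_n).$$
In dimensions $8$ and $24$, we have $\rho(B_n)<\rho_+(B_n)=\rho_L(B_n)$.
\end{corollary}

\begin{proof}
The first inequality is Theorem~\ref{th:main}. Cohn and Zhao \cite[\S3]{CZ}
proved that the Cohn--Elkies bound is at least as strong as the bound of
Kabatiansky and Levenshtein \cite{KL}. That is, there are functions $f$ as in
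Proposition~\ref{p:lp}, for $K=B_n$, with
$$\Vol(\tfrac12B_n)\frac{f(0)}{\hf(0)}\le2^{-(0.599+o(1))n}.$$
Therefore $\rho_+(B_n)\ge2^{-(0.401+o(1))n}$, and $2^{-0.401}>0.757$.

In dimensions 8 and 24 there are such functions for which the left side equals
$\delta_L(B_n)$, by Viazovska \cite{Viazovska} and by Cohn, Kumar, Miller,
Radchenko, and Viazovska \cite{CKMRV}. So $\rho_+(B_n)=\rho_L(B_n)$, and
Theorem~\ref{th:small} gives the strict inequality.
\end{proof}

\section{Other comments}
\label{s:other}

We have not determined the exponential rate of $\rho(B_n)$. It lies between
$\frac12$ and $0.6014$. The interesting possibility is that it equals
$\frac12$, so that cubature with real weights behaves as if balls tiled space.
We also do not know whether $\rho(K)\le c^n$ for all symmetric convex bodies,
with an absolute constant $c<1$.

For the cross polytope, Theorem~\ref{th:dyadic} is exponentially better than
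the Minkowski--Hlawka bound. We have not shown that it beats every lattice
formula. That would need a stronger upper bound on the packing density of the
cross polytope than any that we know.

None of our results says that a positive formula can beat the best lattice for
the Euclidean ball itself. Corollary~\ref{c:gap} rules this out in dimensions 8
and 24. On the other hand, the proof of Theorem~\ref{th:nine} applies to any
symmetric convex body between $\sqrt2B_9$ and $K$ whose boundary meets the ball
only at the roots. So it does happen for bodies arbitrarily close to the ball
in $\R^9$.

The proof of Theorem~\ref{th:nine} gives no estimate of the gap, and it does
not pass to higher dimensions by taking products. For instance, the lattice
generated by $D_9\times\{0\}$ and $(h,\frac12)$ has covolume 1 and is
admissible for $K\times[-1,1]$, so it ties with $X\times\Z$. It would be good
to know whether $\rho_L(K)/\rho_+(K)$ is unbounded, as $\rho_L(K)/\rho(K)$ is.

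\end{document}
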